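\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathcal W}
\newcommand{\A}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fs}{\mathfrak s}
\newcommand{\e}{\mathbf e}
\newcommand{\pa}{\partial}
\newcommand{\vt}{\vartheta}
\newcommand{\tS}{\widetilde S}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Classification of superconformal algebras]
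{Quasi-finite Lie superalgebras, locality, and the classification of
superconformal algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\bf 2020 Mathematics Subject Classification}: 17B65, 17B68, 17B69, 17B70}

\begin{abstract}
We classify the simple Lie superalgebras which contain the Witt algebra and are
quasi-finite of polynomial growth as modules over it. Those on which $L_0$ acts
diagonalizably are the known superconformal algebras. This proves the conjecture
of Kac and van de Leur, in its usual form which includes the Cheng--Kac algebra.
Without diagonalizability exactly one more series appears. The main step is to
show that every such superalgebra is spanned by the modes of finitely many
mutually local fields. We deduce that only the $N\le4$ superconformal algebras
can have non-trivial unitarizable modules of positive energy.

\bigskip
\noindent{\bf Key words}: Superconformal algebras, quasi-finite representations,
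Lie conformal superalgebras, unitarizable representations.
\end{abstract}
\maketitle

\section{Introduction}

The symmetries of a two-dimensional superconformal field theory form a graded Lie
superalgebra, which contains the Virasoro algebra and acts on a space of states
with finite dimensional energy levels. Graded modules with finite dimensional
homogeneous subspaces are called quasi-finite, after Kac and Radul \cite{KR}. Lam
and Zhang \cite{LZ} classified the irreducible quasi-finite highest weight modules,
and the unitarizable ones among them, over $\widehat{\rm gl}_{\infty|\infty}$ and two
of its orthosymplectic subalgebras. These algebras arise in the study of the super
$W_{1+\infty}$ algebra \cite{CW}. Results of this kind start from a given
superalgebra. Behind them lies the question of which superalgebras can occur.

In this paper we answer that question for simple Lie superalgebras whose adjoint
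module is itself quasi-finite and of polynomial growth. Let $\W$ be the Witt
algebra, with its usual basis $L_n$. Following Kac and van de Leur \cite{KL}, a
{\em superconformal algebra} is a simple complex Lie superalgebra containing $\W$
such that $\ad L_0$ is diagonalizable, its eigenspaces have bounded dimensions,
and its eigenvalues lie in finitely many cosets of $\Z$. Kac and van de Leur
described the series
\[
W(N),\qquad S(N;\gamma)',\qquad K(N;\epsilon)'
\]
of general, divergence free and contact vector fields on a super circle, and
conjectured in 1988 that there are no others. An exceptional algebra $CK(6)$ was
found later \cite{ChK1,GLS}, and the conjecture is now understood to include it.

Recall what is known about this problem. For Lie algebras it is covered by
Mathieu's classification of simple graded Lie algebras of finite growth \cite{M2}.
For superalgebras, Fattori and Kac \cite{FK} classified the finite simple Lie
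conformal superalgebras, extending \cite{DK,K2}. Their theorem applies when the
algebra is assumed to be spanned by the modes of finitely many mutually local
fields. The definition of \cite{KL} contains no such assumption. Kac, Martinez and
Zelmanov \cite{KMZ} solved the analogous problem for Jordan superalgebras. Iohara
and Mathieu \cite{IM} classified the equivariant bilinear maps between
$\W$-modules of the intermediate series, and some of these maps are not local. The
recent work \cite{MMZ} classifies cuspidal modules over the known superconformal
algebras of positive rank. To our knowledge the conjecture itself has remained open.

Our main result, Theorem~\ref{main}, proves the conjecture, and does so under
weaker hypotheses. The dimensions need only grow polynomially. If $\ad L_0$ is not
required to be diagonalizable, then the list has to be enlarged by exactly one
series $\tS(N)'$, with $N$ even. In Theorem~\ref{graded} we obtain the same list
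for all graded simple Lie superalgebras of finite growth which contain $\W$ as a
graded subalgebra. In Theorem~\ref{unitary} we show that unitarizable modules of
positive energy can exist only for the familiar algebras with at most four
supersymmetries. We do not treat graded simple superalgebras without a Witt
subalgebra.

The method is to prove that locality is automatic. Billig and Futorny \cite{BF}
discovered that a $\W$-module with bounded multiplicities is annihilated by
certain quadratic elements. In terms of $L(z)=\sum L_nz^{-n}$, their result says
that $(z-w)^mL(z)L(w)=0$ for large $m$. The new observation is that this identity
and the Leibniz rule force any two of the series $[L(z),u]$, with $u$ in the
superalgebra, to be mutually local. These series are close relatives of the cover
of a module constructed in \cite{BF}. We show that they generate a finite Lie
conformal superalgebra, to which the theorem of Fattori and Kac can be applied. It
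then remains to determine the possible twists. For this we use annihilation
algebras as in \cite{DK,FK}, and the spectral flow of \cite{SS}. Related results on
automorphisms and twisted forms are in \cite{CaK,KLP}.

The paper is organized as follows. Section~\ref{prelim} collects facts on
$\W$-modules and Lie conformal superalgebras. Section~\ref{algebras} defines the
superalgebras in the classification and states the results quoted from
\cite{FK,K3}. Locality is proved in Section~\ref{locality}, the classification in
Section~\ref{classification}, and the application to unitarizable modules in
Section~\ref{unitarizable}.

\section{Preliminaries}\label{prelim}

The ground field is $\C$. Subalgebras and ideals are $\Z_2$-graded, and $\g'$
denotes the derived algebra of $\g$. We put $\e(s)=\exp(2\pi\sqrt{-1}\,s)$.

\subsection{Quasi-finite modules over the Witt algebra}
The Witt algebra $\W$ has basis $L_n$, $n\in\Z$, with $[L_m,L_n]=(m-n)L_{m+n}$. For
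a $\W$-module $M$ and $j\in\C$, let $M_j$ be the generalized eigenspace of $L_0$
with eigenvalue $-j$. Thus $L_nM_j\subset M_{j+n}$. We call $M$ {\em quasi-finite}
if $M=\bigoplus_jM_j$, every $M_j$ is finite dimensional, and the $j$ with $M_j\ne0$
lie in finitely many cosets of $\Z$. Such a module has {\em polynomial growth} if
$\dim M_j$ is bounded by a polynomial in $|j|$, and is {\em bounded} if $\dim M_j$
is bounded by a constant.

For $\sigma\in\C/\Z$ and $\Delta\in\C$, the tensor density module $V(\sigma,\Delta)$
has basis $v_j$, $j\in\sigma$, with
\[
L_mv_j=((\Delta-1)m-j)v_{m+j}.
\]
It is irreducible unless $\sigma=\Z$ and $\Delta\in\{0,1\}$. In these two cases the
composition factors are the trivial module, which embeds in $V(\Z,1)$, and the
submodule of $V(\Z,0)$ spanned by the $v_j$ with $j\ne0$.

\begin{thm}[\cite{M1}]\label{mathieu}
An irreducible $\W$-module on which $L_0$ is diagonalizable with finite
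dimensional eigenspaces is a highest weight module, a lowest weight module, or a
subquotient of some $V(\sigma,\Delta)$.
\end{thm}

\begin{lem}\label{length}
A quasi-finite $\W$-module $M$ of polynomial growth has finite length, and each of
its composition factors embeds in some $V(\sigma,\Delta)$. In particular $M$ is
bounded.
\end{lem}

\begin{proof}
Let $V$ be an irreducible subquotient of $M$. The eigenvectors of $L_0$ span a
non-zero submodule, so Theorem~\ref{mathieu} applies to $V$. Suppose that $V$ is
non-trivial and has a highest weight vector $v$. Then $L_0v=hv$ with $h\ne0$. Choose
a positive integer $k$ with $24h/k\notin\Z$. The elements $L_{kn}/k$ span a copy of
$\W$, for which $v$ has highest weight $h/k$. At central charge zero the Kac
determinant vanishes only at the weights $((3r-2s)^2-1)/24$ with $r,s$ positive
integers \cite{KRa}. Hence $v$ generates a Verma module over this copy of $\W$,
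which contradicts polynomial growth. Lowest weight modules are excluded in the same
way. Therefore $V$ embeds in some $V(\sigma,\Delta)$.

Let $J$ be a finite set containing $0$ and a non-zero element of each coset which
occurs in $M$. Every irreducible subquotient $V$ has $V_j\ne0$ for some $j\in J$. So
the length of $M$ is at most $\sum_{j\in J}\dim M_j$.
\end{proof}

When we say that a Lie superalgebra $\g$ contains $\W$, an embedding of $\W$ in
$\g_{\bar0}$ is understood to be fixed, and $\g$ is a $\W$-module by the adjoint action.

\begin{lem}\label{ideal}
Let $\g$ contain $\W$, and put $P=[\W,\g]$. Then the ideal generated by $\W$ is $P+[P,P]$.
\end{lem}

\begin{proof}
As $\W$ is perfect, $\W\subset P=[\W,P]$. For $X\in\W$, $p\in P$ and $u\in\g$ we have
\[
[u,[X,p]]=[X,[u,p]]-[[X,u],p]\in P+[P,P].
\]
So $[\g,P]\subset P+[P,P]$. Moreover $[\g,[P,P]]\subset[[\g,P],P]\subset[\g,P]$.
\end{proof}

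\subsection{Lie conformal superalgebras}\label{conformal}
A {\em Lie conformal superalgebra} \cite{K1} is a $\Z_2$-graded $\C[\pa]$-module $R$
with an even bracket $[a_\lambda b]=\sum_n\frac{\lambda^n}{n!}a_{(n)}b\in R[\lambda]$
such that
\begin{gather*}
[(\pa a)_\lambda b]=-\lambda[a_\lambda b],\qquad
[a_\lambda b]=-(-1)^{|a||b|}[b_{-\lambda-\pa}a],\\
[a_\lambda[b_\mu c]]=[[a_\lambda b]_{\lambda+\mu}c]+(-1)^{|a||b|}[b_\mu[a_\lambda c]].
\end{gather*}
It is {\em finite} if it is finitely generated over $\C[\pa]$. Torsion elements are
central, so a finite simple one is a free module of positive rank.

Let $\theta$ be a diagonalizable automorphism of $R$, and write $R^j$ for its
eigenspace with eigenvalue $\e(j)$. Put
\[
\Lie(R,\theta)=\bigoplus_{j\in\C}R^j/(\pa+j)R^j,
\]
and let $a[j]$ be the class of $a\in R^j$ in the $j$-th summand. This is a Lie
superalgebra with
\begin{equation}\label{modes}
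[a[j],b[k]]=\sum_n\frac{j^n}{n!}\,(a_{(n)}b)[j+k].
\end{equation}
Brackets with a single element $a[s]$ are again the modes of one element of $R$:
\begin{equation}\label{onemode}
[b[j-s],a[s]]=c[j],\qquad\text{where}\quad c=\sum_n\frac{(-\pa-s)^n}{n!}\,b_{(n)}a.
\end{equation}

The {\em annihilation algebra} of a finite $R$ is
$\A(R)=R\otimes_{\C[\pa]}\C[[x]]$, where $\pa$ acts on $\C[[x]]$ as $-d/dx$, with
\[
[a\otimes f,b\otimes g]=\sum_n\frac1{n!}\,a_{(n)}b\otimes f^{(n)}g.
\]
It carries the derivation $d/dx$, and automorphisms of $R$ act on it. For any Lie
superalgebra $\A$ with an even derivation $T$ and an automorphism $\vt$ commuting
with $T$, we define the subalgebra
\[
\A[T,\vt]=\bigoplus_{j\in\C}\{X\in\A\mid TX=jX,\ \vt X=\e(j)X\}.
\]

Suppose that $R$ is free of rank $r$. Then $\A(R)\cong\C[[x]]^r$, with the $x$-adic
topology, and the $j$-eigenspace of $d/dx$ is $R\otimes e^{jx}\cong R/(\pa+j)R$. So
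$a[j]\mapsto a\otimes e^{jx}$ identifies $\Lie(R,\theta)$ with $\A(R)[d/dx,\theta]$.
Infinitely many distinct exponentials span a dense subspace of $\C[[x]]$. Hence
$\A(R)[k\,d/dx,\theta]$ is dense in $\A(R)$ for every positive integer $k$.

We shall also use the following form of the Chinese remainder theorem. Let $R$ be a
perfect Lie superalgebra or Lie conformal superalgebra, with distinct maximal
ideals $I_1,\dots,I_k$. Then
\begin{equation}\label{crt}
R/(I_1\cap\dots\cap I_k)\cong R/I_1\oplus\dots\oplus R/I_k.
\end{equation}
Indeed, an iterated bracket of $I_2,\dots,I_k$ lies in their intersection and maps
onto $R/I_1$.

\section{Lie superalgebras of vector fields}\label{algebras}

\subsection{Vector fields on the super circle}
Let $A_N=\C[t,t^{-1}]\otimes\Lambda(\eta_1,\dots,\eta_N)$ and $W(N)=\Der A_N$. The
divergence is
\[
\dv\Big(f\pa_t+\sum f_i\pa_{\eta_i}\Big)=\pa_tf+\sum(-1)^{|f_i|}\pa_{\eta_i}f_i.
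\]
For $\gamma\in\C$ put $S(N;\gamma)=\{D\in W(N)\mid\dv(t^\gamma D)=0\}$. For
$\epsilon\in\{0,1\}$, let $K(N;\epsilon)$ consist of the $D\in W(N)$ which multiply
the form
\[
t^{-1}dt+\eta_1d\eta_1+\dots+\eta_{N-1}d\eta_{N-1}+t^\epsilon\eta_Nd\eta_N
\]
by a function. The Cheng--Kac algebra $CK(6)$ is a subalgebra of $K(6;0)$, recalled
below. The algebras
\begin{equation}\label{list}
W(N)\ (N\ge0),\quad S(N;\gamma)'\ (N\ge2),\quad K(N;\epsilon)'\ (N\ge1),\quad CK(6)
\end{equation}
are superconformal \cite{KL,ChK1,GLS}, and the conjecture asserts that this list is
complete. The algebra $K(N;0)$ is of Ramond type. The algebra $K(N;1)$ is of
Neveu--Schwarz type for odd $N$, and is the twisted contact algebra for even $N$.

For even $N\ge2$ we also need
\[
\tS(N)=\{D\in W(N)\mid\dv\big(t^{-1}(1+\eta_1\cdots\eta_N)D\big)=0\}.
\]

\subsection{Formal vector fields}
Let $\cO=\C[[x]]\otimes\Lambda(\xi_1,\dots,\xi_N)$, and put $\pa_i=\pa_{\xi_i}$,
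$\Xi=\xi_1\cdots\xi_N$ and $\cE=\sum\xi_i\pa_i$. Let $W(1|N)$ be the Lie superalgebra
of continuous derivations of $\cO$. Let $S(1|N)$ be its divergence free subalgebra,
and $K(1|N)$ the contact subalgebra for the form $dx+\sum\xi_id\xi_i$. One has
$S(1|N)=S(1|N)'\oplus\C\,\Xi\pa_x$ for $N\ge2$. Let $E(1|6)\subset K(1|6)$ be the
exceptional subalgebra. Then $CK(6)$, in its Ramond form, is $E(1|6)\cap W(6)$, where
$t=e^x$ and $\eta_i=\xi_i$.

We call the simple linearly compact Lie superalgebras
\[
W(1|N)\ (N\ge2),\quad S(1|N)'\ (N\ge2),\quad K(1|N)\ (N\ge0),\quad E(1|6)
\]
{\em standard}. Note that $W(1|0)=K(1|0)$ and $W(1|1)\cong K(1|2)$. Setting
$\deg x=2$ and $\deg\xi_i=1$ gives every standard algebra a grading
$\A=\prod_{k\ge-2}\fa_k$. We write $\A^k=\prod_{l\ge k}\fa_l$ and $U=\fa_{-1}$. The
following facts are known \cite{K3,ChK2,FK}.

\begin{enumerate}
\item[(a)] The space $\fa_k$ has parity $k$, and $\fa_{-2}=\C\pa_x$. The bracket
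$U\times U\to\C\pa_x$ is a non-degenerate symmetric form. The map
$\ad\pa_x:\fa_{k+2}\to\fa_k$ is onto for all $k$. The grading is transitive: no
non-zero element of $\fa_k$, $k\ge0$, commutes with $\fa_{-2}\oplus\fa_{-1}$.
\item[(b)] The algebra $E(1|6)$ agrees with $K(1|6)$ in degrees $\le0$. In degree one,
$K(1|6)$ is the $\mathfrak{so}_6$-module $\C^6\oplus\Lambda^3_+\oplus\Lambda^3_-$, and
$E(1|6)$ is $\C^6\oplus\Lambda^3_+$.
\item[(c)] The continuous derivations of $\A$ form the semidirect sum
$\ad\A\rtimes\fo$. Here $\fo=0$ unless $\A=S(1|N)'$. For $S(1|N)'$ with $N\ge3$, the
algebra $\fo$ is spanned by $\ad\cE$ and $\ad(\Xi\pa_x)$. For $S(1|2)'$ it is a copy
of $\mathfrak{sl}_2$ which contains these two derivations and annihilates $\A_{\bar0}$.
\end{enumerate}
In the last case $\fo$ has degree zero, since the grading element $2x\pa_x+\cE$ lies
in $\A_{\bar0}$. So in all cases $\fo$ preserves every $\A^k$.

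\begin{thm}[\cite{FK}]\label{FK}
A finite simple Lie conformal superalgebra $Q$ is isomorphic to a current algebra
${\rm Cur}\,\fs$, with $\fs$ a finite dimensional simple Lie superalgebra, or to one
of $W_N$, $S_{N,a}$, $\tS_N$, $K_N$ $(N\ne4)$, $K_4'$, $CK_6$. One has
$\A({\rm Cur}\,\fs)=\fs\otimes\C[[x]]$, and $\A(K_4')$ is a central extension of
$K(1|4)$. In the remaining cases $\A(Q)$ is isomorphic to a standard algebra.
\end{thm}

For $Q=\tS_N$, with $N\ge2$ even, $\A(Q)$ is the derived algebra of
$\{D\in W(1|N)\mid\dv((1+\Xi)D)=0\}$, and $d/dx$ acts as $\ad\pa_x$. A change of
coordinates turns it into $S(1|N)'$.

\section{Locality}\label{locality}

\subsection{Products of Virasoro fields}
We use formal series whose exponents in each variable run over a coset of $\Z$.
Multiplication of $\sum A_{j,k}z^{-j}w^{-k}$ by $z-w$ replaces $A_{j,k}$ by
$A_{j+1,k}-A_{j,k+1}$. Hence this series is annihilated by $(z-w)^p$ if and only if,
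for every $s$, the function $j\mapsto A_{j,s-j}$ is a polynomial of degree less than $p$.

Put $L(z)=\sum_nL_nz^{-n}$. Then $(z-w)^2[L(z),L(w)]=0$. The constant term in $z$ of
$(z-w)[L(z),L(w)]$ is
\begin{equation}\label{recover}
[L_1,L(w)]-w[L_0,L(w)]=2wL(w).
\end{equation}
For $m\ge2$ let
\[
F_m=(z_1-w_1)^m(z_1-w_2)^m(z_2-w_1)^m(z_2-w_2)^m.
\]

\begin{lem}\label{four}
Let $B$ be a bilinear map on the enveloping algebra ${\mathcal U}(\W)$, with values in
a vector space. If
\[
F_m\,B\big(L(z_1)L(z_2),\,L(w_1)L(w_2)\big)=0,
\]
then $(z-w)^{12m}B(L(z),L(w))=0$.
\end{lem}

\begin{proof}
The polynomial $F_m$ is symmetric in $z_1,z_2$ and in $w_1,w_2$. So it annihilates
\[
G=B\big([L(z_1),L(z_2)],\,[L(w_1),L(w_2)]\big).
\]
The series $G$ is also annihilated by $(z_1-z_2)^2$ and $(w_1-w_2)^2$, and therefore
by $J^3$, where $J$ is the ideal generated by $z_1-z_2$ and $w_1-w_2$. Since
$(z_2-w_2)^{4m}\in F_m+J$, we get $(z_2-w_2)^{12m}G=0$. Multiply this by
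$(z_1-z_2)(w_1-w_2)$ and take the constant term in $z_1$ and $w_1$. By \eqref{recover}
the result is $4z_2w_2(z_2-w_2)^{12m}B(L(z_2),L(w_2))=0$.
\end{proof}

The next proposition is due to Billig and Futorny \cite{BF} for weight modules. We
include a proof, as we do not assume $L_0$ to be diagonalizable.

\begin{prop}\label{BF}
For every bounded $\W$-module $M$ there is an $m\ge2$ such that
$(z-w)^mL(z)L(w)=0$ on $M$.
\end{prop}

\begin{proof}
On $V(\sigma,\Delta)$ one can take $m=3$, since $L_kL_{s-k}v_j$ is a polynomial of
degree at most two in $k$. By Lemma~\ref{length} it remains to treat extensions.
Suppose that the identity holds, with exponent $m$, on a submodule of $M$ and on the
quotient. Then
\[
(z_1-w_1)^m(z_2-w_2)^mL(z_1)L(w_1)L(z_2)L(w_2)=0\quad\text{on }M.
\]
After multiplication by $(z_2-w_1)^m(z_1-w_2)^m$, the two middle factors may be
interchanged. Now apply Lemma~\ref{four}, with $B(X,Y)$ the action of $XY$ on $M$.
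\end{proof}

In the rest of this section, $\g$ is a Lie superalgebra which contains $\W$ and is a
bounded $\W$-module. It need not be simple. We write $L(z)u$ for $[L(z),u]$.

\begin{thm}\label{local}
There is an integer $p$ such that
\[
(z-w)^p\,[L(z)u,\,L(w)v]=0\qquad\text{for all }u,v\in\g.
\]
\end{thm}

\begin{proof}
Take $m$ as in Proposition~\ref{BF} for $M=\g$. The Leibniz rule gives
\begin{align*}
L(z_1)L(w_1)[L(z_2)u,L(w_2)v]
={}&[L(z_1)L(z_2)u,\,L(w_1)L(w_2)v]\\
&+[L(w_1)L(z_2)u,\,L(z_1)L(w_2)v]\\
&+[L(z_1)L(w_1)L(z_2)u,\,L(w_2)v]\\
&+[L(z_2)u,\,L(z_1)L(w_1)L(w_2)v].
\end{align*}
The left hand side and the last two terms are annihilated by $(z_1-w_1)^m$. The
second term on the right is annihilated by $(z_2-w_1)^m$. Hence $F_m$ annihilates the
first term on the right. Apply Lemma~\ref{four} with $B(X,Y)=[Xu,Yv]$.
\end{proof}

\begin{rem}
The proof applies to every $\W$-equivariant bilinear map between bounded modules. This
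is consistent with the existence of non-local maps \cite{IM}. For example, let $f$ be a
one-form without residue, twisted by a non-integral power of $t$. Taking its primitive
is a non-local operation. But the primitive of a Lie derivative of $f$ is a contraction
of $f$, which is local.
\end{rem}

\subsection{The conformal superalgebra of fields}
A {\em field of class} $\sigma\in\C/\Z$ in a bounded module $M$ is a family
$a=(a_j)_{j\in\sigma}$ with $a_j\in M_j$. The $a_j$ are its {\em modes}, and we write
$a(z)=\sum a_jz^{-j}$. On the direct sum over $\sigma$ of the spaces of fields, define
\[
(\pa a)_j=-ja_j,\qquad\theta a=\e(\sigma)a.
\]
Let $\cF(M)$ be spanned by those fields $a$ for which $j\mapsto L_{s-j}a_j$ is a
polynomial for every $s$. It is a $\C[\pa]$-module.

\begin{lem}\label{finite}
The $\C[\pa]$-module $\cF(M)$ is finitely generated.
\end{lem}

\begin{proof}
For a submodule $M'\subset M$, the sequence $0\to\cF(M')\to\cF(M)\to\cF(M/M')$ is exact.
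By Lemma~\ref{length}, and since $\C[\pa]$ is Noetherian, we may assume that
$M=V(\sigma,\Delta)$. If $a_j=f(j)v_j$, then
\[
L_{s-j}a_j=((\Delta-1)s-\Delta j)f(j)v_s.
\]
Let $a\in\cF(M)$. If $\Delta\ne1$, comparison of two values of $s$ shows that $f$ is a
polynomial. If $\Delta=1$, then $jf(j)$ is a polynomial. So $\pa$ maps $\cF(M)$ into the
free module of rank one formed by the polynomial $f$. Its kernel has dimension at most one.
\end{proof}

Two fields $a,b$ in $\g$ are {\em mutually local} if some power of $z-w$ annihilates
$[a(z),b(w)]$. Equivalently, there are fields $a_{(n)}b$, zero for large $n$, such that
\begin{equation}\label{ope}
[a_j,b_k]=\sum_n\frac{j^n}{n!}\,(a_{(n)}b)_{j+k}.
\end{equation}
These fields are unique, and $\pa a$ and $b$ are again mutually local.

We need Dong's lemma \cite{K1}: if $a,b,c$ are pairwise local, then $a_{(n)}b$ and $c$
are mutually local. Its usual proof works in our setting. For large $p$, the series
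$[[a(z),b(w)],c(y)]$ is annihilated by $(z-w)^p$. By the Jacobi identity it is also
annihilated by $(z-y)^p(w-y)^p$, and hence by $(w-y)^{3p}$. By \eqref{ope} and
interpolation, $(a_{(n)}b)(w)$ is a linear combination of finitely many of the series
$w^{-j}[a_j,b(w)]$.

For $u\in\g_s$ define the field $\phi_u$ by
\[
(\phi_u)_j=[L_{j-s},u],\qquad\text{that is,}\qquad\phi_u(z)=z^{-s}L(z)u.
\]
The field $L=(L_j)_{j\in\Z}$ equals $\frac12(\phi_{L_0}-\phi_{L_1})$. Let $R$ be the
smallest space of fields which contains all $\phi_u$ and is closed under $\pa$ and the
products $a_{(n)}b$. By Theorem~\ref{local} and Dong's lemma, $R$ is well defined and
its fields are pairwise local.

\begin{thm}\label{structure}
The space $R$ is a finite Lie conformal superalgebra, and $\theta$ is a diagonalizable
automorphism of it. The map
\[
\pi:\Lie(R,\theta)\to\g,\qquad a[j]\mapsto a_j,
\]
is a homomorphism with central kernel. Its image is the ideal of $\g$ generated by $\W$.
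\end{thm}

\begin{proof}
The axioms of a Lie conformal superalgebra are polynomial identities in $\lambda$ and
$\mu$. They follow from \eqref{ope} and the axioms for $\g$, by letting $\lambda$ and
$\mu$ run over cosets of $\Z$. Classes add under the products, so $\theta$ is an
automorphism. Every field in $R$ is local with respect to $L$. Hence $R\subset\cF(\g)$,
and $R$ is finite by Lemma~\ref{finite}.

The map $\pi$ is a homomorphism by \eqref{modes} and \eqref{ope}. The modes of the
$\phi_u$ span $P=[\W,\g]$. So the image of $\pi$ is the subalgebra generated by $P$,
and Lemma~\ref{ideal} identifies it with the ideal generated by $\W$.

The kernel of $\pi$ is spanned by elements $a[s]$ with $a_s=0$. For such an element and
any field $b\in R$, all modes of the field $c$ in \eqref{onemode} vanish. Thus $c=0$,
and $a[s]$ is central.
\end{proof}

\section{The classification}\label{classification}

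\subsection{Reduction to formal vector fields}

\begin{prop}\label{reduction}
Let $\g$ be a simple Lie superalgebra which contains $\W$ and is a bounded $\W$-module.
Then there are a standard algebra $\A$, a continuous even derivation $T$ of $\A$, and a
continuous automorphism $\vt$ commuting with $T$, with the following properties.
\begin{enumerate}
\item[(i)] $\vt$ is diagonalizable with finitely many eigenvalues.
\item[(ii)] $T$ preserves no proper open subspace of $\A$.
\item[(iii)] $T$ is the sum of an inner derivation and a nilpotent derivation. It is
inner if $\ad L_0$ is diagonalizable on $\g$.
\item[(iv)] $\g\cong\A[T,\vt]'$. If $\A\ne K(1|4)$, then $\g\cong\A[T,\vt]$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $R$ and $\theta$ from Theorem~\ref{structure}. As $\g$ is simple, $\pi$ is onto and
its kernel is the centre of $\Lie(R,\theta)$.

Let $I\ne0$ be a $\theta$-stable ideal of $R$. Its modes span a non-zero ideal of $\g$.
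So every $u\in\g_s$ is a mode $a_s$ of some $a\in I$. Then
\[
\phi_u=\sum_n\frac{(-\pa-s)^n}{n!}\,L_{(n)}a\in I,
\]
and hence $I=R$. In particular $R$ is perfect.

Since $R$ is finite, it has a maximal ideal. Every simple quotient of $R$ has positive
rank, so by \eqref{crt} this ideal has only finitely many translates under $\theta$. Their
intersection is $\theta$-stable, and hence zero. Using \eqref{crt} again, we obtain
\[
R=Q\oplus\theta Q\oplus\dots\oplus\theta^{k-1}Q,
\]
where $Q$ is a finite simple ideal with $\theta^kQ=Q$. Let $a\mapsto\bar a$ be the
projection to $Q$, and put $\vt=\theta^k|_Q$ and $T=k\,d/dx$. The projection maps $R^j$
isomorphically onto the eigenspace of $\vt$ with eigenvalue $\e(kj)$. Therefore
$a[j]\mapsto\bar a\otimes e^{jx}$ is an isomorphism
\[
\Lie(R,\theta)\cong\A(Q)[T,\vt].
\]
Properties (i) and (ii) are clear for $\A(Q)\cong\C[[x]]^r$.

Put $\nu=L_{(0)}-\pa$. This operator commutes with $\pa$ and preserves $Q$. By
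\eqref{ope}, $(\nu a)_j=(\ad L_0+j)a_j$. As $\g$ is bounded, $\nu$ is nilpotent, and it is
zero if $\ad L_0$ is diagonalizable. On $\A(Q)$ we have
\[
\nu\otimes1=d/dx+\ad(\bar L\otimes1),
\]
which proves (iii) for $\A(Q)$. It also shows that $Q$ is not a current algebra. Indeed,
in $\fs\otimes\C[[x]]$ one has $(d/dx+\ad X)^n(u\otimes x^n)\equiv n!\,u$ modulo $x$, for
all $n$ and $X$.

By Theorem~\ref{FK}, the quotient $\A$ of $\A(Q)$ by its centre is standard, and the
centre is zero unless $\A=K(1|4)$. Properties (i)--(iii) pass to $\A$. Since
$\A(Q)[T,\vt]$ is dense in $\A(Q)$, its centre is its intersection with the centre of
$\A(Q)$. So $\g$ is isomorphic to the image of $\A(Q)[T,\vt]$ in $\A[T,\vt]$.

Finally, take two joint eigenvectors of $T$ and $\vt$ in $\A$. The bracket of their lifts
to $\A(Q)$ does not depend on the lifts, so it is a joint eigenvector. Hence the image
contains $\A[T,\vt]'$. As $\g$ is perfect, (iv) follows.
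\end{proof}

\subsection{Normal forms}
Conjugating $T$ and $\vt$ simultaneously by a continuous automorphism of $\A$ does not
affect (i)--(iv). We use this freedom to simplify the pair.

\begin{lem}\label{filtration}
Every continuous automorphism of a standard algebra $\A$ preserves the subspaces $\A^k$.
If it is diagonalizable with finitely many eigenvalues, then it is conjugate to one which
preserves the subspaces $\fa_k$.
\end{lem}

\begin{proof}
Let $X$ be even and not in $\A^0$. Its component in $\fa_{-2}$ is non-zero. By (a), an
$\ad X$-stable subspace containing $\A^k$ also contains $\A^{k-1}$. So $\ad X$ preserves
no proper open subspace. On the other hand, the elements of $\A^0$ preserve $\A^0$. This
characterizes $\A^0_{\bar0}$ intrinsically. By (a) we also have
\begin{gather*}
\A^0_{\bar1}=\{Y\in\A_{\bar1}\mid[Y,\A_{\bar1}]\subset\A^0_{\bar0}\},\qquad
\A^{-1}=\A^0+\A_{\bar1},\\
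\A^{k+1}=\{Y\in\A^k\mid[Y,\A^{-1}]\subset\A^k,\ [Y,\A]\subset\A^{k-1}\}\qquad(k\ge0).
\end{gather*}
This proves the first assertion.

Let $\vt$ be diagonalizable with finitely many eigenvalues, and let $G$ be the derivation
which acts on $\fa_k$ as $k$. Conjugation by $\vt$ is also diagonalizable with finitely many
eigenvalues. So the $\vt$-invariant component of $G$ is a finite sum
$G_1=\sum c_r\vt^rG\vt^{-r}$ with $\sum c_r=1$. It is a derivation which acts on
$\A^k/\A^{k+1}$ as $k$. By completeness, its $k$-eigenspace $\mathfrak b_k$ lies in $\A^k$
and maps isomorphically onto $\A^k/\A^{k+1}$. The resulting maps $\fa_k\to\mathfrak b_k$
define a continuous automorphism of $\A$, and $\vt$ preserves every $\mathfrak b_k$.
\end{proof}

\begin{lem}\label{linear}
Suppose that $(T,\vt)$ satisfies {\rm(i)} and {\rm(ii)}. After conjugation, $\vt$ is induced
by a linear substitution of the $\xi_i$. This substitution is diagonal for $W(1|N)$ and
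$S(1|N)'$, lies in $O(N)$ for $K(1|N)$, and lies in $SO(6)$ for $E(1|6)$. Moreover
\begin{equation}\label{Tform}
T=\ad(\pa_x+Y)+\delta,
\end{equation}
where $Y\in\A^0$ and $\delta\in\fo$ are even and $\vt$-invariant.
\end{lem}

\begin{proof}
By Lemma~\ref{filtration} we may assume that $\vt$ preserves the grading. By (c) and (ii),
the component of $T$ of degree $-2$ is $c\ad\pa_x$ with $c\ne0$. Conjugating by an
automorphism which acts on $\fa_k$ as $\lambda^k$, we make $c=1$. This component commutes with
$\vt$, so $\vt\pa_x=\pa_x$. Thus $\vt|_U$ is a semisimple element of $O(U)$. By
transitivity it determines $\vt$. We distinguish four cases.

If $\A=K(1|N)$, every element of $O(U)=O(N)$ is induced by a linear substitution.

If $\A=E(1|6)$, let $g\in O(6)$ be the substitution which agrees with $\vt$ on $U$. The
transitivity of $K(1|6)$ and induction on the degree show that $g$ agrees with $\vt$ on $\A$.
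By (b), $g$ preserves $\Lambda^3_+$. So $\det g=1$.

Let $\A=W(1|N)$ with $N\ge2$, or $\A=S(1|N)'$ with $N\ge3$. Then $U$ is spanned by the $\pa_i$
and by the maximal isotropic subspace $U_+=\sum\C\,\xi_i\pa_x$. The algebra $\fa_0$ acts
irreducibly on $U_+$ and on $U/U_+$, and the common kernel of these actions is
$\fn=\sum\C\,\xi_i\xi_j\pa_x$. So $\fn$ is the largest ideal of $\fa_0$ acting nilpotently on
$U$. Hence $\vt$ preserves $\fn$ and $U_+=[\fn,U]$. The stabilizer of $U_+$ in $O(U)$ is
$GL(N)\ltimes\exp\fn$. This group acts on $\A$ by graded automorphisms fixing $\pa_x$, and its
semisimple elements are conjugate to diagonal substitutions.

Let $\A=S(1|2)'$. Then $[\fa_0,\fa_0]\cong\mathfrak{sl}_2$ and $\fo$ act on $U$ as the two
simple ideals of $\mathfrak{so}(U)=\mathfrak{so}_4$. Exponentiating them, we see that every
element of $SO(U)$ is induced by a graded automorphism fixing $\pa_x$. The diagonal
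substitutions give a maximal torus of $SO(U)$. Elements of $O(U)$ with determinant $-1$
interchange the two ideals, while $\vt$ preserves the first. So $\vt|_U$ lies in $SO(U)$, and
is conjugate into the torus.

In all cases $\vt$ now normalizes $\fo$. Hence \eqref{Tform} follows from (c).
\end{proof}

\begin{lem}\label{rectify}
Let $\vt$ be a diagonalizable graded automorphism fixing $\pa_x$, and let $T$ be as in
\eqref{Tform}. Then $T$ is conjugate to $\ad\pa_x+\delta$ by an automorphism commuting with $\vt$.
\end{lem}

\begin{proof}
Suppose that $Y\in\A^k$, with $k\ge0$ even, and let $Y_k$ be its component in $\fa_k$. By (a)
there is a $\vt$-invariant $Z\in\fa_{k+2}$ with $[\pa_x,Z]=Y_k$. Then $TZ\in Y_k+\A^{k+2}$, and
\[
e^{\ad Z}\,T\,e^{-\ad Z}=T-\ad\big(TZ+\tfrac12[Z,TZ]+\cdots\big).
\]
This is again of the form \eqref{Tform}, with the same $\delta$ and with $Y\in\A^{k+2}$. The
product of the successive conjugations converges.
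\end{proof}

\subsection{The classification theorem}

\begin{thm}\label{main}
Let $\g$ be a simple Lie superalgebra which contains $\W$ and is a quasi-finite $\W$-module of
polynomial growth. Then $\g$ is isomorphic to one of the algebras \eqref{list}, or to $\tS(N)'$
with $N\ge2$ even. If $\ad L_0$ is diagonalizable, then $\g$ is isomorphic to one of the
algebras \eqref{list}. In particular, the conjecture of Kac and van de Leur holds.
\end{thm}

\begin{proof}
By Lemma~\ref{length}, $\g$ is bounded. Take $(\A,T,\vt)$ from Proposition~\ref{reduction}. By
Lemmas~\ref{linear} and \ref{rectify} we may assume that $\vt$ is a linear substitution and
$T=\ad\pa_x+\delta$. The element $\delta$ is the class of $T$ modulo inner derivations. By (iii)
it is ad-nilpotent in $\fo$, and it is zero if $\ad L_0$ is diagonalizable.

We first make a computation which is used in every case. Suppose that $T=\ad\pa_x$ and
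$\vt\xi_i=\e(s_i)\xi_i$. Put
\begin{equation}\label{coordinates}
t=e^x,\qquad\eta_i=e^{s_ix}\xi_i.
\end{equation}
These elements and $t^{-1}$ generate a copy of $A_N$ in $\cO$. Inspection of monomials shows that
$W(1|N)[T,\vt]$ is the free $A_N$-module generated by
\[
\pa_x=t\pa_t+\sum s_i\eta_i\pa_{\eta_i}\qquad\text{and}\qquad e^{-s_ix}\pa_i=\pa_{\eta_i}.
\]
So $W(1|N)[T,\vt]=W(N)$, and $\A[T,\vt]=\A\cap W(N)$. This settles the case $\A=W(1|N)$, where
$\g\cong W(N)$.

{\em The case $\A=S(1|N)'$.} We claim that we may take $\delta=\beta\ad(\Xi\pa_x)$ with
$\beta\in\C$. For $N\ge3$ this follows from ad-nilpotence, as $[\cE,\Xi\pa_x]=N\,\Xi\pa_x$. For
$N=2$, a diagonal substitution which fixes a non-zero nilpotent element of
$\fo\cong\mathfrak{sl}_2$ acts trivially on $\fo$. We may then conjugate $\delta$ by the group
generated by $\exp\fo$, which commutes with $\vt$ and fixes $\pa_x$. This proves the claim.

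If $\beta\ne0$, then $N$ is even and $\vt\,\Xi=\Xi$, so we may choose $\sum s_i=0$. Whatever the
value of $\beta$, put $y=(1-\beta\Xi)x$. In the coordinates $y,\xi_1,\dots,\xi_N$ we have
$T=\ad\pa_y$ and $\vt y=y$. Use \eqref{coordinates} with $y$ in place of $x$. The volume element
becomes
\[
[dx|d\xi]=(1+\beta\Xi)[dy|d\xi]=t^\gamma(1+\beta\Xi)[dt|d\eta],\qquad\gamma=\sum s_i-1.
\]
If $\beta=0$, then $S(1|N)\cap W(N)=S(N;\gamma)$. If $\beta\ne0$, then $\gamma=-1$ and
$\Xi=\eta_1\cdots\eta_N$, and after rescaling $\eta_1$ we get $S(1|N)\cap W(N)=\tS(N)$. The algebra
$\g\cong S(1|N)'\cap W(N)$ lies in $S(1|N)\cap W(N)$, contains its derived algebra, and is perfect.
Hence $\g\cong S(N;\gamma)'$ or $\g\cong\tS(N)'$. The second possibility requires $\delta\ne0$.

{\em The cases $\A=K(1|N)$ and $\A=E(1|6)$.} Here $T=\ad\pa_x$. The semisimple orthogonal
substitution $\vt$ can be written as $\vt_0\,\e(\ad h)$. Here $h\in\mathfrak{so}_N\subset\fa_0$ is
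semisimple, and $\vt_0$ is the identity or a reflection, with $\vt_0h=h$. For $E(1|6)$, $\vt_0$ is
the identity. The operator $\ad h$ commutes with $T$ and $\vt_0$, and is diagonalizable with
finitely many eigenvalues. Decomposing into its eigenspaces gives
\[
\A[\ad\pa_x,\vt]=\A[\ad(\pa_x-h),\vt_0]\cong\A[\ad\pa_x,\vt_0],
\]
where the isomorphism comes from Lemma~\ref{rectify}. For $E(1|6)$ this is $CK(6)$. For $K(1|0)$
it is $W(0)$.

For $K(1|N)$ with $N\ge1$, we may assume that $\vt_0$ fixes $\xi_1,\dots,\xi_{N-1}$ and multiplies
$\xi_N$ by $(-1)^\epsilon$. Take $s_1=\dots=s_{N-1}=0$ and $s_N=-\epsilon/2$ in \eqref{coordinates}.
Then $dx+\sum\xi_id\xi_i$ becomes the form which defines $K(N;\epsilon)$. By (iv),
$\g\cong K(N;\epsilon)'$.
\end{proof}

The grading need not be assumed to come from $L_0$.

\begin{thm}\label{graded}
Let $\g=\bigoplus_{i\in\Z}\g^i$ be a graded Lie superalgebra without non-zero proper graded ideals,
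such that $\dim\g^i$ is bounded by a polynomial in $|i|$. Suppose that $\g$ contains $\W$ with
$L_n\in\g^{nd}$ for some integer $d$. Then $\g$ is isomorphic to one of the algebras \eqref{list},
or to $\tS(N)'$ with $N\ge2$ even.
\end{thm}

\begin{proof}
As $\g^0$ is finite dimensional, $d\ne0$. The operator $\ad L_0$ preserves every $\g^i$. Let $D$ be
the derivation which acts on $\g^i\cap\g_j$ as $j-i/d$. It annihilates $\W$. Each of its eigenspaces
$\g(\alpha)$ is a quasi-finite $\W$-module of polynomial growth, with
$\g(\alpha)_j\subset\g^{d(j-\alpha)}$.

Suppose that $\W$ acts non-trivially on $\g(\alpha)$. Since $\W$ is perfect, $\g(\alpha)$ has a
non-trivial composition factor. By Lemma~\ref{length}, $\g(\alpha)_j\ne0$ for all non-zero $j$ in some
coset of $\Z$. So $\g(\alpha)$ meets the finite dimensional space $\bigoplus_{0\le i<2|d|}\g^i$
non-trivially. This can happen for only finitely many $\alpha$. By Lemma~\ref{ideal}, $\g=P+[P,P]$ with
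$P=[\W,\g]$. Hence $D$ has finitely many eigenvalues, and $\g$ is a bounded $\W$-module.

In particular $\g$ has finite length, and it is perfect. By \eqref{crt}, its maximal ideals form a
finite non-empty set. The divisible group $\{e^{sD}\mid s\in\C\}$ acts trivially on this set. So a
maximal ideal is stable under $D$ as well as $\ad L_0$. It is therefore graded, and hence zero. Thus
$\g$ is simple, and Theorem~\ref{main} applies.
\end{proof}

We finally check that the additional series cannot be omitted.

\begin{prop}
For even $N\ge2$, the algebra $\tS(N)'$ satisfies the hypotheses of Theorems~\ref{main} and
\ref{graded}. It is not isomorphic to any algebra in \eqref{list}.
\end{prop}

\begin{proof}
Put $t=e^x$ and $\eta_i=\xi_i$, and let $\g=\Lie(\tS_N,{\rm id})=\A(\tS_N)\cap W(N)$. Then
$\tS(N)'\subset\g\subset\tS(N)$. A direct computation shows that the elements
\[
L_n=-(1-\Xi)\,t^n\Big(t\pa_t+\frac nN\,\cE\Big)
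\]
lie in $\tS(N)$ and span a copy of $\W$. As $\W$ is perfect, they lie in $\g$. The operator $-\ad L_0$
is the difference of $\ad(t\pa_t)$ and the nilpotent operator $\ad(\Xi t\pa_t)$, and these two commute.
So $\g_j$ is the component of degree $j$ in $t$. Thus $\g$ is bounded and its ideals are graded.

The centre of $\g$ is zero, because $\g$ is dense in $\A(\tS_N)$. By \eqref{onemode}, a non-zero ideal
contains all the $c[j]$ for some non-zero $c\in\tS_N$. By \eqref{modes}, the elements $c$ with this
property form an ideal of the simple algebra $\tS_N$. Hence $\g$ is simple, and $\g=\tS(N)'$.

Suppose now that $\g$ contains an even element $h$ for which $\ad h$ is diagonalizable with finite
dimensional eigenspaces, as every algebra in \eqref{list} does. Let $\cN\subset A_N$ be the ideal generated
by the $\eta_i$. The algebra $\g_{\bar0}$ maps onto $\Der(A_N/\cN)\cong\W$. The only ad-diagonalizable
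elements of $\W$ are the multiples of $t\pa_t$, so we may assume that $h$ maps to $t\pa_t$.

The space $\g_{\bar1}$ contains the fields $(1-\Xi)t^n\pa_i$. So it maps onto the $\C[t,t^{-1}]$-dual of
$\cN/\cN^2$. This dual therefore has a $\C[t,t^{-1}]$-basis of eigenvectors of $h$, and so has $\cN/\cN^2$.
It follows that $h$ is locally finite on $A_N$. Its locally nilpotent part is a derivation of $A_N$ which
commutes with $\g$, and hence with the closure $\A(\tS_N)$ of $\g$. Such a derivation is zero. So $h$ is
diagonalizable on $A_N$, and there is an even $f\in\cN$ with $h(te^f)=te^f$. That is,
\begin{equation}\label{flux}
t^{-1}h(t)+h(f)=1.
\end{equation}

For $g\in A_N$, let $I(g)$ be the coefficient of $t^{-1}\Xi$ in $t^{-1}(1+\Xi)g$. Integration by parts gives
$I(Dg)=0$ for all $D\in\tS(N)$. The map $D\mapsto t^{-1}D(t)$ is a one-cocycle, so $I(t^{-1}D(t))=0$ for all
$D\in\tS(N)'$. Applying $I$ to \eqref{flux} gives $0=1$, a contradiction.
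\end{proof}

\section{Unitarizable representations}\label{unitarizable}

Let $\g$ satisfy the hypotheses of Theorem~\ref{main}, and let $\hat\g$ be a central extension of $\g$ by an
even element $C$. Lift the $L_n$ so that they satisfy the Virasoro relations. Let $\omega$ be an even
anti-linear anti-involution of $\hat\g$ with $\omega(L_n)=L_{-n}$. As in \cite{LZ}, a $\hat\g$-module is
{\em unitarizable} if it has a positive definite Hermitian form for which $\omega(X)$ is adjoint to $X$. It has
{\em positive energy} if $C$ acts by a scalar and $L_0$ is diagonalizable with real eigenvalues bounded below.
We call it {\em non-trivial} if $\hat\g$ does not act by scalars.

The central extensions of the algebras \eqref{list} are known \cite{KL,ChK1,GLS}. Non-split ones exist only for
$W(N)$ with $N\le2$, for $S(2;\gamma)'$, and for $K(N;\epsilon)'$ with $N\le4$.

\begin{thm}\label{unitary}
If $\hat\g$ has a non-trivial unitarizable module of positive energy, then $\g$ is isomorphic to $\W$, to
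$K(N;\epsilon)'$ with $1\le N\le4$, or to $S(2;\gamma)'$.
\end{thm}

\begin{proof}
Let $M$ be such a module. The elements acting by scalars form a proper ideal of $\hat\g$, which is $\C C$
because $\g$ is simple. Let $X\in\hat\g$ satisfy $(\ad L_0+j)^rX=0$. Since $L_0$ is diagonalizable on $M$, the
element $(\ad L_0+j)X$ acts as zero. Hence $\ad L_0$ is diagonalizable on $\g$, and its eigenvalues are real. By
Theorem~\ref{main}, $\g$ is in the list \eqref{list}.

Next we show that the Virasoro central charge of $M$ is non-zero, following \cite{G}. Suppose that it is zero, and
let $v$ be a unit vector with $L_0v=hv$. For large $k$, the vector $v$ is a highest weight vector of weight $h'=h/k$
for the elements $L_{kn}/k$. The Gram determinant at level two is $4h'^2(8h'-5)$, which is negative for large $k$
unless $h=0$. So $L_0$ acts as zero, a contradiction. Therefore $\hat\g$ is not split. Since $W(1)\cong K(2;0)$, it
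remains to exclude $\g=W(2)$.

In that case put $\cE=\eta_1\pa_{\eta_1}+\eta_2\pa_{\eta_2}$. The solvable radical of $\g_{\bar0}$ is
$\C[t,t^{-1}]\cE\oplus\fn$, where $\fn=\C[t,t^{-1}]\eta_1\eta_2\pa_t$. Its derived algebra is the abelian ideal $\fn$.
Hence $\fn$ is stable under $\omega$ and $\W$. The bracket of lifts of two elements of $\fn$ is central. As $\ad\cE$
acts on $\fn$ by $2$, it multiplies this bracket by $4$, so the bracket vanishes.

Since $\fn$ is an infinite dimensional bounded $\W$-module, $\fn_j\ne0$ for some $j>0$. Lift a non-zero element of
$\fn_j$ to an eigenvector $X$ of $\ad L_0$. Then $X$ lowers the energy by $j$, so it is locally nilpotent on $M$. It
also commutes with its adjoint $\omega(X)$. If $X^2v=0$, then $\|\omega(X)Xv\|=\|X^2v\|=0$, and so $Xv=0$. Thus $X$
acts as zero on $M$, a contradiction.
\end{proof}

\end{document}
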